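# The explicit Springer correspondence for classical symmetric pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vilonen and Xue classified the character sheaves of the classical symmetric pairs, that is, the Fourier transforms of the sheaves $\mathrm{IC}(\mathcal O,\mathcal E)$ on nilpotent orbits. We determine the transform itself. For every $(\mathcal O,\mathcal E)$, a rule on signed Young diagrams gives the support and the local system of $\mathfrak F\,\mathrm{IC}(\mathcal O,\mathcal E)$.

## 1. Known results and what is new

Let $(G,K)$ be a symmetric pair and $\mathfrak p\subset\mathfrak g$ the $(-1)$-eigenspace of the involution. The Fourier transform $\mathfrak F$ is a bijection from the simple $K$-equivariant perverse sheaves on the nilpotent cone of $\mathfrak p$ to the character sheaves.

The target of this bijection is well understood.

* Vilonen–Xue [VX] list the character sheaves of the classical pairs and prove completeness by counting. Earlier cases are AI [CVX], AII [G, H] and AIII [L].
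* Liu–Tsai–Vilonen–Xue [LTVX] construct all cuspidal character sheaves on graded Lie algebras. Their supports are found in [LVX], and the stable exceptional cases are made explicit in [X].

The bijection itself is known in type AII and for special families, such as the sheaves on orbits with $x^2=0$ studied in [CVX2]. In type AI a more precise description is conjectured in [CVX, §7]. To my knowledge it has not been determined in types AI, BDI and CI, where nontrivial local systems and Hecke algebras at $-1$ occur.

We determine it in these three types (Theorem A), with a closed formula in type AI (Corollary B). Theorem C treats the easier types AIII, CII and DIII. Exceptional and spin groups are not treated.

The proof identifies restriction of character sheaves to slices with *real* parabolic restriction. This uses the hyperkähler idea of Chen–Nadler [CN]. The combinatorics is modelled on Kashiwara's signature rule and the Fock spaces of [KMPY].

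## 2. Statement of results

### 2.1 Labels

Until §8, apart from Theorem C, we consider three cases.

* **AI:** $K=O(V)$, $\mathfrak p$ is the space of self-adjoint operators, and $V^+=V$.
* **BDI:** $V=V^+\oplus V^-$ is an orthogonal sum and $K=O(V^+)\times O(V^-)$.
* **CI:** $V=V^+\oplus V^-$ is a sum of Lagrangians and $K=GL(V^+)$.

In the last two cases $\mathfrak p$ consists of the elements of $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$ that exchange $V^+$ and $V^-$. Put $n=\dim V^+$ and $N=\dim V$.

Nilpotent orbits are given by signed Young diagrams [CM]. Call all rows *good* in AI, the odd rows in BDI, and the even rows in CI. The other rows come in *bad pairs*. A good row of length $l$ has:

* a *height* $t$, equal to $l$ in AI and to $\lceil l/2\rceil$ otherwise;
* a *class* $\eta$, equal to $0$ if its kernel vector lies in $V^+$ and to $1$ otherwise;
* a *parity* $k=t+\eta\in\mathbb Z/2$.

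The component group $A(\lambda)$ of the centralizer is generated by the sign changes of the good rows. An irreducible local system is therefore a choice of *marks* $\varepsilon\in\mathbb Z/2$ on the good rows, equal on identical rows. A *label* $b$ is a marked diagram, and $\mathrm{IC}_b$ is its sheaf. The *shape* of $b$ is its underlying partition.

### 2.2 The signature rule

A *letter* is a triple $(t,\eta,u)$ with $t\in\mathbb Z$ and $u\in\mathbb Z/2$. It has the length and parity of a good row of height $t$ and class $\eta$.

Fix a *colour* $\gamma\in\mathbb Z/2$ and a *residue* $i\in\mathbb Z/2$. A letter has sign $+$ if $u+\gamma k=i$, and sign $-$ otherwise. *Raising* replaces $(t,\eta,u)$ by $(t+1,\eta,u+\gamma+1)$, which changes the sign. *Lowering* is the inverse.

Define a word $W(b)$ as follows.

1. List the good rows by decreasing height. Let $\pi_a$ be the number of rows of parity $k_a$ among the first $a$. Make row $a$ a letter by
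$$u_a=\varepsilon_a+\pi_a+c(k_a),\qquad c(k)=\begin{cases}(n+1)(k+1)&\text{AI},\\ N(k+1)&\text{BDI},\\ n+1&\text{CI}.\end{cases}\tag{1}$$
Identical rows get alternating signs. In AI and CI, end the list with one or two rows of length $0$ and mark $0$ in each class, so that the last of each class has sign $-$.
2. Within each height, put first the rows that are first of their class and have sign $+$. Put last those that are last of their class and have sign $-$. Keep the others as adjacent pairs $-+$ of one class.
3. Write a bad pair of length $l$ as two letters of lengths $l-1,l+1$, of opposite classes, with signs $+-$. Place them between the longer and the shorter rows. In BDI, append a bad pair of length $0$ unless the word already ends in a minus letter of length $1$.

The order chosen for the two classes will not matter. *Freeze* the minus letters of length $0$ in AI and CI, and the last letter in BDI.

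Among the unfrozen letters, cancel adjacent pairs $-+$ repeatedly. There remain $\ell^+(b)$ plus signs followed by $\ell^-(b)$ minus signs. Let $\tilde e^\gamma_i$ lower the leftmost surviving minus, and let $\tilde f^\gamma_i$ raise the rightmost surviving plus. By Lemma 3.1 the result is the word of a label with $n$ changed by one. Its marks are read off from (1).

### 2.3 Terminal labels

A label is *terminal* if none of the four operators $\tilde e_i^\gamma$ applies. For $a\ge1$ define $I_a$ on terminal labels as follows.

* **AI:** add a row of length $2a$ with mark $0$.
* **CI:** add one row of length $2a$ in each class, with marks $0$.
* **BDI:** if the number of good rows shorter than $2a$ is even, add a bad pair of length $2a$. If it is odd, add rows of lengths $2a+1$ and $2a-1$, both with the parity and mark of the longest good row shorter than $2a$. In both cases, then change the marks of all good rows shorter than $2a$.

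A terminal label is *reduced* if it lies in the image of no $I_a$. By Lemma 3.3, every terminal label is uniquely $I_\tau\xi=I_{\tau_1}I_{\tau_2}\cdots\xi$, with $\tau$ a partition and $\xi$ reduced.

### 2.4 Local systems

Let $y\in\mathfrak p$. In AI put $V_0=0$, $W=V$, $S=y$ and $C=\mathbb C$. Otherwise let $V_0$ be the generalized kernel of $y$, and put $W=V^+\cap V_0^\perp$, $S=y^2|_W$ and $C=\mathbb C^\times$. Then $S$ is self-adjoint, where in CI we give $W$ the form $\langle\cdot,y\,\cdot\rangle$.

Let $\Sigma_{m,d,\mu}$ be the set of $y$ such that $y|_{V_0}$ has diagram $\mu$, and $S$ has $m$ Jordan blocks of size $1$ and $d$ of size $2$, with distinct eigenvalues. Orthogonal sums of standard blocks give a splitting
$$\pi_1^K(\Sigma_{m,d,\mu})=A(\mu)\times\big((\mathbb Z/2)^{m+d}\rtimes B_{m,d}\big),$$
where $B_{m,d}$ is the braid group of $m$ simple and $d$ double points in $C$.

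Let $\mathcal H_m$ be the affine Hecke algebra of $GL_m$ at $q=-1$, so that $(T_j+1)^2=0$ and $T_jX_jT_j=-X_{j+1}$. For a module $\rho$, let $e_i\rho$ be the generalized $(-1)^i$-eigenspace of $X_m$, viewed as an $\mathcal H_{m-1}$-module. Put $\tilde e_i\rho=\operatorname{soc}e_i\rho$.

Take $\mathcal H_{m_\gamma}$-modules $\rho^\gamma$ with $m_0+m_1=m$ (and $X_1=1$ in AI), a partition $\tau$ of $d$, and a label $\xi$ with diagram $\mu$. Give colour $\gamma$ to $m_\gamma$ of the simple points. Let the subgroup preserving this colouring act on $\rho^0\otimes\rho^1\otimes[\tau^t]$ as follows.

* For points of colour $\gamma$, half twists act by $-(-1)^\gamma T_j$, and the factors $\mathbb Z/2$ act by $(-1)^\gamma$. The loop of the first point around $0$ acts by $(-1)^{\dim V_0^+}X_1$.
* The double points act through the Specht module $[\tau^t]$ of $S_d$.
* $A(\mu)$ acts by the character of $\xi$ times the determinant on $\mathfrak p(V_0)$.

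Twist by the monodromy of $\prod(a-a')^{1/2}$, taken over $a$ of colour $0$ and $a'$ of colour $1$. Inducing to the whole group gives a local system $\mathcal L(\rho^0,\rho^1,\tau,\xi)$.

### 2.5 The theorems

**Theorem A.** *Apply operators $\tilde e_i^\gamma$ to a label $b$, in any order, until a terminal label $I_\tau\xi$ is reached. Let $\mu$ be the diagram of $\xi$, and let $m_\gamma$ be the number of steps of colour $\gamma$. There is a unique simple $\mathcal H_{m_\gamma}$-module $\rho^\gamma$ that the corresponding sequence of operators $\tilde e_i$ takes to the trivial $\mathcal H_0$-module, and*
$$\mathfrak F\,\mathrm{IC}_b=\mathrm{IC}\big(\Sigma_{m_0+m_1,|\tau|,\mu},\ \mathcal L(\rho^0,\rho^1,\tau,\xi)\big).$$

In particular, $\mathfrak F\,\mathrm{IC}_b$ has full support exactly when the number of steps is the rank of the pair. For split pairs this identifies the $(\mathcal O,\mathcal E)$ that give the cuspidal sheaves of [VX, Theorem 1.1].

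For the group $S(O_p\times O_q)$ used in [VX], restrict the equivariance. Both sides stay simple unless all rows are even. In that case both split into two conjugate summands, usually named I and II, and we do not fix these names.

A partition whose consecutive parts, including zeros, differ by at most $1$ is determined by the parities of its parts. Its transpose is $2$-regular.

**Corollary B.** *In type AI let $b=(\lambda,\varepsilon)$. Define two such partitions $\alpha^0,\alpha^1$ by*
$$\begin{aligned}\alpha^0_a\equiv\alpha^1_a&\equiv\varepsilon_a+\#\{\text{odd parts}<\lambda_a\}&&(\lambda_a\text{ even}),\\ \alpha^0_a+1\equiv\alpha^1_a&\equiv\varepsilon_a+\#\{\text{even parts}>\lambda_a\}&&(\lambda_a\text{ odd}),\end{aligned}$$
*with $\varepsilon_a=0$ on zero parts. Then $\lambda=\alpha^0+\alpha^1+2\tau$, and $\rho^\gamma$ is the simple module of the finite Hecke algebra with $2$-regular label $(\alpha^\gamma)^t$.*

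In types AIII, CII and DIII all centralizers are connected. Put $h=1$ in AIII and $h=2$ otherwise. Remove from a diagram $\lambda$, as often as possible, $2h$ rows of equal length, $h$ of each sign. Let $\nu$ be the partition recording these lengths, and let $\mu$ be the remaining diagram.

**Theorem C.** *In these types, with the strata $\check{\mathcal O}_{k,\mu}$ of [VX], we have $\mathfrak F\,\mathrm{IC}(\mathcal O_\lambda)=\mathrm{IC}(\check{\mathcal O}_{|\nu|,\mu},[\nu^t])$.*

**Example.** For $(Sp_4,GL_2)$ the rule gives the following table. Subscripts are classes.

| diagram | marks | $(m_0,m_1)$ | $\tau$ | $\mu$ |
|---|---|---|---|---|
| $1^4$ | none | $(2,0)$ | $\emptyset$ | $\emptyset$ |
| $2_\eta1^2$ | $0$ | $(0,2)$ | $\emptyset$ | $\emptyset$ |
| $2_\eta1^2$ or $4_\eta$ | $1$ | $(0,1)$ | $\emptyset$ | $2_\eta$ |
| $2_\eta^2$ | $1$ | $(1,0)$ | $\emptyset$ | $2_\eta$ |
| $2_02_1$ | $00$ | $(0,0)$ | $(1)$ | $\emptyset$ |
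| $2_02_1$ | $01$ or $10$ | $(1,1)$ | $\emptyset$ | $\emptyset$ |
| $2_02_1$ | $11$ | $(2,0)$ | $\emptyset$ | $\emptyset$ |
| $2_\eta^2$ or $4_\eta$ | $0$ | $(0,0)$ | $\emptyset$ | the same diagram |

## 3. Combinatorial lemmas

When $(\gamma,i)$ is fixed we omit it from the notation.

**Lemma 3.1.** *The operators $\tilde e$ and $\tilde f$ are mutually inverse partial maps on labels.*

*Proof.* The pairs $-+$ of step 2 always cancel. The rest of the word splits into blocks $-^A(+-)^m+^B$, one between heights $t+1$ and $t$ for each $t$. Here $A$ and $B$ are subsets of the set $H$ of classes, and $m$ counts bad pairs. Cancelling inside a block shows that $\tilde f$ acts along the strings
$$(\emptyset,0,\{\eta\})\to(\{\eta\},0,\emptyset),\qquad(\emptyset,m,H)\to(\emptyset,m+1,\emptyset)\to(H,m,\emptyset),$$
$$(\emptyset,m+1,\{\eta\})\to(H,m,\{\eta\}),\qquad(\{\eta\},m,H)\to(\{\eta\},m+1,\emptyset).$$
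Only the first string occurs in AI. All other blocks cancel completely. In the last block of BDI, the only move turns the bad pair of length $0$ into two rows of length $1$.

So the form of the word is preserved. In AI and CI a move changes both $\pi$ and $c$ by one at each frozen letter. Hence rows of length $0$ keep mark $0$. ∎

**Lemma 3.2.** *In AI and CI, a label is terminal exactly when all rows are even and all marks are $0$. In BDI, number the good rows starting from the shortest. A label is terminal exactly when:*

* *no good length occurs in both classes;*
* *rows $2j-1$ and $2j$ have the same parity and mark;*
* *each bad pair has an even number of shorter good rows.*

*Proof.* Give each row the vector $r=(r^0,r^1)=(u,u+k)$. The vectors of two rows of different parities agree in exactly one coordinate.

Read the words from the right. For each $\gamma$, record the multiset $M^\gamma$ of residues $i$ of the plus signs not yet cancelled. In AI and CI it starts with the entries $r^\gamma$ of the first zero row of each class. In BDI the convention on the last letter amounts to starting with $M^0=M^1=\{0,1\}$.

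The label is terminal exactly when every step of the following process is possible. At each height, remove $r^\gamma+1$ from $M^\gamma$ for the last row of each class present, and then insert $r^\gamma$ for the first row of each class. A bad pair requires $M^0=M^1=\{0,1\}$ and changes nothing.

In AI this says $r_a=r_{a+1}+(1,1)$. By (1), consecutive rows then have the same parity and mark.

In CI, inductively, $M^\gamma$ consists of the entries of the latest row of each parity. For one $\gamma$ these entries coincide. This excludes bad pairs and forces each row to have the mark of the preceding row of its parity. That condition also suffices.

In BDI, the initial state allows a bad pair or any one row, but not both classes at one height. A row leads to the state $M^\gamma=\{r^\gamma,r^\gamma\}$. This state allows neither a bad pair nor both classes. The next row must have vector $r+(1,1)$, and it restores the initial state. ∎

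**Lemma 3.3.** *The map $(\tau,\xi)\mapsto I_\tau\xi$ is a bijection from pairs (partition, reduced label) to terminal labels.*

*Proof.* This is clear in AI and CI. In BDI, Lemma 3.2 shows that the $I_a$ preserve terminal labels, and from the definition they commute.

Say that a label *jumps at $2a$* if it has an even number of good rows shorter than $2a$, and has rows of lengths $2a\pm1$ with equal parities and different marks. The image of $I_a$ consists of the terminal labels with a bad pair or a jump at $2a$. The inverse removes a bad pair if there is one, and otherwise the two rows of the jump. It then changes the marks of the shorter rows.

For $a'\ne a$, the operator $I_{a'}$ creates no bad pair or jump at $2a$. Indeed, it changes the marks at both lengths $2a\pm1$ or at neither. If it adds a row of length $2a\pm1$, the number of good rows shorter than $2a'$ is odd. If the number shorter than $2a$ is even, a row of that length, parity and mark was therefore already present. Existence and uniqueness of $(\tau,\xi)$ follow by induction. ∎

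## 4. Vanishing cycles and real restriction

Write $\hat H$ for the Fourier–Sato transform [KS] with respect to the trace form, so that
$$\hat H_y=R\Gamma_c(\{x:\operatorname{Re}\langle x,y\rangle\le0\},H).$$
On $\mathfrak p$ we have $\mathfrak FH=\hat H[\dim\mathfrak p]$. For $g=\operatorname{Re}\langle\cdot,y_0\rangle$ put $\phi_{y_0}H=R\Gamma_{\{g\ge0\}}(H)|_{g=0}$. On $\mathfrak p$ this is the perverse-exact vanishing cycle functor.

Let $\mathfrak g_{\mathbb R}$ be the real form attached to the pair. Lemma 4.1 and Proposition 4.2 hold for all classical pairs.

**Lemma 4.1.** *Let $U$ be $\mathfrak p$ or $\mathfrak g_{\mathbb R}$, and let $H$ be equivariant with nilpotent support. Let $y_0\in U$ be semisimple, with centralizer $U_0\subset U$. Then $\phi_{y_0}H$ is supported on $U_0$. Near $y_0$, the restriction $\hat H|_{y_0+U_0}$ is the translate of $\widehat{\phi_{y_0}H}$, equivariantly for the stabilizer of $y_0$.*

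*Proof.* The singular support of $H$ consists of commuting pairs. This gives the first claim.

Write $U=U'\oplus\mathbb R$ with last coordinate $c=g$. For $t>0$, the transform of $H(x',tc)$ is $\hat H(y',c^*/t)=\hat H(ty',c^*)$. The transform commutes with nearby cycles in $t$ [KS, §3.7]. So it takes the specialization of $H$ along $U'$ to that of $\hat H$ along $\mathbb Ry_0$. The former is conic in $x'$ and $c$ separately, so it may be transformed first in $c$ and then in $x'$. Setting $c^*=1$ shows that $\widehat{\phi_{y_0}H}$ is the specialization of $\hat H$ at $y_0$.

Near $y_0$, the sheaf $\hat H$ is pulled back from the transversal slice $y_0+U_0$. On the slice, its singular support consists of pairs $(y,x)$ with $x\in U_0$ nilpotent and $[x,y]=0$. Such an $x$ is orthogonal to $y-y_0$. So the restriction is constant along rays from $y_0$, and it equals its specialization. ∎

Fix a Hermitian metric on $V$ compatible with the given structures. Then $\mathfrak g_{\mathbb R}$ is the sum of the Hermitian part of $\mathfrak p$ and the anti-Hermitian part of $\mathfrak k$.

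**Proposition 4.2.** *Let $y_0\in\mathfrak p$ be Hermitian, and let $\mathfrak n\subset\mathfrak g_{\mathbb R}$ be the sum of the positive eigenspaces of $\operatorname{ad}y_0$. Identify nilpotent orbits in $\mathfrak p$ and $\mathfrak g_{\mathbb R}$ by their signed diagrams. For an invariant function $f$ on the nilpotent cone, and nilpotent $x$ commuting with $y_0$,*
$$(\phi_{y_0}f)(x)=\int_{\mathfrak n}f(x+v)\,d\chi_c(v).$$
*The left side is computed in $\mathfrak p$ and the right side in $\mathfrak g_{\mathbb R}$.*

*Proof.* Consider chains of Hermitian spaces with $V_0=V$, and maps $a_j:V_{j-1}\to V_j$ and $b_j:V_j\to V_{j-1}$ satisfying, for $j\geq1$,
$$a_jb_j=b_{j+1}a_{j+1},\qquad a_ja_j^*-b_j^*b_j=a_{j+1}^*a_{j+1}-b_{j+1}b_{j+1}^*.$$
Let $\mathcal M$ be the set of Hermitian triples $T$ given by $T_1+\sqrt{-1}\,T_2=b_1a_1$ and $2T_3=b_1b_1^*-a_1^*a_1$. This is the hyperkähler quotient description of the nilpotent cone [KP, KSw, CN]. The map $T\mapsto T_1+\sqrt{-1}\,T_2$ is a homeomorphism from $\mathcal M$ onto the nilpotent cone of $\mathfrak{gl}(V)$. Rotations of triples preserve $\mathcal M$ and the Jordan type.

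The set $\mathcal M$ is closed under direct sums and unitary conjugation. Conjugating the equations and rotating shows that it is closed under $T\mapsto-\bar T$. So it is stable under the involutions defining $\mathfrak g$ and $\mathfrak k$.

Taking fixed points, the set $\{T\in\mathcal M:T_1,T_2\in\mathfrak p,\ T_3\in\mathfrak k\}$ is homeomorphic to the nilpotent cone of $\mathfrak p$ by $T_1+\sqrt{-1}\,T_2$. It is homeomorphic to that of $\mathfrak g_{\mathbb R}$ by $T_1+\sqrt{-1}\,T_3$. The resulting semialgebraic homeomorphism of cones preserves $T_1$, and therefore preserves $g$.

It also preserves Jordan types and direct sums, and is equivariant for the maximal compact subgroup. So it matches orbits, row by row. On the real side, the class of a good row is the signature of the form in BDI. In CI it is the signature of $\langle x\,\cdot,\cdot\rangle$, as one sees by degenerating a row of length $2t$ to $t$ rows of length $2$ of the same class. Thus we may compute $\phi_{y_0}f$ in $\mathfrak g_{\mathbb R}$.

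Let $Rf$ be the right side of the formula. A closed half-space has $\chi_c=0$, so for $y\in U_0$,
$$\int_{\mathfrak n}\hat f(y+v)\,d\chi_c(v)=(-1)^{\dim\mathfrak n}\,\widehat{Rf}(y).$$
For $y$ near $y_0$, the set $y+\mathfrak n$ lies in one orbit. Hence $\hat f(y)=\widehat{Rf}(y)=\widehat{Rf}(y-y_0)$. Now apply Lemma 4.1 and Fourier inversion. ∎

Take $y_0$ with $\dim W=1$, $S=1$ and kernel $V'$. In AI this means a projector of rank one. Its stabilizer is $\{\pm1\}\times K(V')$. Write $E=\phi_{y_0}$, and put $E=0$ if no such $y_0$ exists.

For a diagram $\lambda$, let $d_{t,\eta}$ be the multiplicities of its good rows, and let $a_t$ be the number of good rows of height $>t$. Let $\lambda[t,\eta]$ be obtained by raising one row $(t,\eta)$ to $(t+1,\eta)$. Let $\lambda[t]$ be obtained by replacing rows $(t,0)$ and $(t,1)$ by a bad pair one box longer. Put
$$D\lambda=2\sum_{d_{t,\eta}\text{ odd}}(-1)^{a_t}\lambda[t,\eta]-4\sum_{d_{t,0}d_{t,1}\text{ odd}}(-1)^{a_t}\lambda[t]+(-1)^{a_0}\lambda\sqcup v,\tag{2}$$
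where $v$ is $(1)$ in AI, $(1_01_1)$ in BDI, and $(2_0)+(2_1)-(1^2)$ in CI.

**Corollary 4.3.** *$(Ef)(\lambda)=\pm(-1)^{|\lambda|}f(D\lambda)$, with the minus sign in CI only.*

*Proof.* Let $x$ be real of type $\lambda$. An element of $\mathfrak n$ sends a new basis vector to some $w\in V'_{\mathbb R}$ (after transposing, in AI). In CI there is also a central coordinate $c\in\mathbb R$.

Let $l$ be minimal with $w\in\ker x^l+\operatorname{im}x$. The codimension $a$ of this subspace is the number of rows longer than $l$. Conjugation by $\exp\mathfrak n$ changes $w$ by an element of $\operatorname{im}x$, so we may assume $x^lw=0$. Suppose $l>0$, and let $\bar w\neq0$ be the image of $w$ in the multiplicity space of rows of length $l$.

* Suppose that the type is AI, or that $l$ is good and $\bar w$ is anisotropic. Then $w$ generates a row that splits off, and we get $\lambda[t,\eta]$. These $w$ form a set with $\chi_c=(-1)^{|\lambda|-a}\chi(S^{d_{t,\eta}-1})$.
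* Suppose that $l$ is good and $\bar w$ is isotropic. Then $w$ lies in a hyperbolic pair of rows, and we get $\lambda[t]$. Here $\chi_c=-(-1)^{|\lambda|-a}\chi(S^{d_{t,0}-1}\times S^{d_{t,1}-1})$.
* Suppose that $l$ is bad. The multiplicity space is symplectic, all $\bar w\neq0$ give the same orbit, and $\chi_c=0$.

In CI the orbit does not depend on $c$ in these cases, which gives a factor $-1$.

The case $l=0$ gives the last term of (2). In CI it splits according to the sign of $c$. ∎

**Equivariant classes.** A nilpotent $x$ together with an involution $s\in K$ fixing it amounts to a pair of diagrams $(\lambda^0,\lambda^1)$, one on each eigenspace of $s$. We record a class in the Grothendieck group by the alternating trace $f(\lambda^0,\lambda^1)$ of $s$ on its stalk at $x$.

By the Lefschetz formula for maps of finite order, taking traces commutes with $\phi$ and with $H\mapsto\hat H$, computed on $\mathfrak p^s$. So Corollary 4.3 also computes $E$ equivariantly. One applies it to $\lambda^0$ or to $\lambda^1$, according to the component of $s$ in $\{\pm1\}$.

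**Rotation.** Consider the path $e^{\sqrt{-1}\theta}y$. In AI let $\theta$ run to $2\pi$. Otherwise let it run to $\pi$, and close the path by the element $j\in K$ acting on $(V^+,V^-)$ by $(1,-1)$ in BDI and by $(\sqrt{-1},-\sqrt{-1})$ in CI. This defines a natural automorphism of monodromic equivariant sheaves, which we call *rotation*. On the data $(W,S)$ it turns $S$ once around.

On the nilpotent side the path is reversed. Let $h$ be a Jacobson–Morozov cocharacter of $x$. Rotation acts at $x$ by $h(-1)$ in AI and by $j\,h(-\sqrt{-1})$ otherwise. This element equals $(-1)^{k+1}$ on a good row. So rotation acts on $\mathfrak F\,\mathrm{IC}_b$ by $(-1)^{\omega(b)}$, where
$$\omega(b)=\sum_{k_a=0}\varepsilon_a.$$
Every character occurring in a stalk of $\mathrm{IC}_b$ has this same value of $\omega$.

Let $E^\gamma$ be the part of $E$ on which $-1\in\{\pm1\}$ acts by $(-1)^\gamma$. Let $e_i^\gamma$ be the part of $E^\gamma$ that changes $\omega$ by $i+n-1$.

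## 5. Words as linear forms

### 5.1 A Clifford module

Let $z_l^{\eta\eta}$ be a variable standing for two good rows of length $l$ and class $\eta$. Let $z_l^{01}=z_l^{10}$ stand for a bad pair of length $l$. Put $z_0=1$, and $z_l=0$ for $l<0$.

Over the polynomial ring in these variables, take the Clifford algebra with generators $\psi_t^\eta$ for $t\in\mathbb Z$ and relations
$$\psi\psi'+\psi'\psi=2(-1)^k\delta_{k,k'}\,z^{\eta\eta'}_{(l+l')/2}.$$
Here $l,k$ and $l',k'$ are the lengths and parities of the two generators. Let $\mathcal F$ be the quotient by the left ideal generated by the $\psi$ of negative length. It is free on the ordered square-free monomials in the other generators.

Define a map $\iota$ from $\mathcal F$ to the span of diagrams. It sends a monomial with weakly decreasing heights to $(-1)^{\sum(a-1)k_a}$ times its diagram. The rows of the $z$'s are included, and zero rows are forgotten. This is consistent with $\psi^2=(-1)^kz$ and $\psi_t^0\psi_t^1=-\psi_t^1\psi_t^0$.

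The rules $\partial\psi_t^\eta=\psi_{t+1}^\eta$ and $\partial z=0$ define a derivation. Put
$$\vartheta=\psi_1\psi_0\ \ (\text{AI}),\qquad\vartheta=\psi_1^0\psi_1^1\ \ (\text{BDI}),\qquad\vartheta=\psi_1^0\psi_0^0-\psi_1^1\psi_0^1-z_1\psi_0^1\psi_0^0\ \ (\text{CI}).$$
The relations give $2\partial\psi+\psi\vartheta=0$ in $\mathcal F$ for every $\psi$ of negative length. So $\mathbb Dp=2\partial p+p\vartheta$ is a well-defined operator on $\mathcal F$.

**Lemma 5.1.** $\iota\mathbb D=D\iota$.

*Proof.* Work with square-free monomials. Raising the $a$-th factor changes the sign in $\iota$ by $(-1)^{a-1}$. When both classes occur at height $t$, use
$$\partial(\psi_t^0\psi_t^1)=\psi_{t+1}^0\psi_t^1-\psi_{t+1}^1\psi_t^0+2(-1)^tz^{01}.$$
This gives the first two sums in (2).

The last term comes from applying $\mathbb D$ to the factors of length zero. We have $\mathbb D1=\vartheta$, and in AI also $\mathbb D\psi_0=\psi_1$. In CI write $A,B,A',B'$ for $\psi_0^0,\psi_0^1,\psi_1^0,\psi_1^1$. Then
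$$\mathbb DA=A'+B'AB-z_1B,\qquad\mathbb DB=B'-A'BA-z_1A,\qquad\mathbb D(AB)=A'B-B'A+z_1.$$
In each case $\iota$ gives the last term of (2). ∎

### 5.2 The pairing

Put $(\zeta,\delta)=(1,1)$, $(N,N)$, $(0,1)$ in AI, BDI, CI respectively. For a class $f$ on $V$ put $\tilde f=(-1)^{n|\lambda^1|}f$. Corollary 4.3 becomes
$$\widetilde{E^\gamma f}=\pm\tfrac12\,\tilde f\circ\big(D\otimes1+(-1)^{\gamma+\zeta}\,1\otimes D\big),\tag{3}$$
with a sign depending only on $V$.

For a word $w$ put $\kappa=\sum k_a$ and
$$v_a=u_a+a+(\zeta+1)k_a+\kappa+n+\delta.$$
Using the ordinary tensor product, define
$$\langle f,w\rangle=\tilde f\Big((\iota\otimes\iota)\prod_a\big(\psi_{t_a}^{\eta_a}\otimes1+(-1)^{v_a}\,1\otimes\psi_{t_a}^{\eta_a}\big)\Big).$$
We also allow factors $z$ in a word. The value of $\tilde f$ does not depend on the tensor factor in which they are placed.

The Clifford relation gives, for adjacent letters $x,x'$ inside $\langle f,\cdot\rangle$,
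$$xx'+x'x=\begin{cases}4(-1)^kz&\text{if }k=k'\text{ and }u\ne u',\\0&\text{otherwise.}\end{cases}\tag{4}$$
In particular, minus letters anticommute and have square zero.

Suppose that the heights in $w$ decrease weakly. Expand the product as a sum over choices $c_a\in\{0,1\}$ of tensor factor. The sign of the term of $f$ has exponent
$$\sum_a(v_a+nl_a)c_a+\sum_{a<a'}(1+c_a+c_{a'})k_{a'}.$$
Since $\sum_{a'<a}(k_a+k_{a'})\equiv a+\pi_a$, the coefficient of $c_a$ is
$$u_a+\pi_a+\zeta k_a+\delta+n(l_a+1)=u_a+\pi_a+c(k_a).$$
This proves the following statement.

$(*)$ For a sorted word, $\langle f,w\rangle$ is a nonzero constant times the multiplicity, in the stalk of $f$ at its diagram, of the character with marks given by (1).

The *family* of $W(b)$ is the set of words obtained by raising some plus letters and lowering some unfrozen minus letters. Order it lexicographically, with $-$ greater than $+$.

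**Proposition 5.2.**

(a) *Suppose that $f$ vanishes on all orbits whose shape is lexicographically greater than that of $b$. Then $\langle f,w\rangle=0$ for $w>W(b)$ in the family. Moreover, $\langle f,W(b)\rangle$ is a nonzero constant times the multiplicity of the character of $b$ in the stalk of $f$.*

(b) *For $w$ in such a family, $\langle ef,w\rangle=\pm\sum\langle f,w'\rangle$, where $w'$ runs over the words obtained by raising one plus letter. The sign depends only on $V$.*

*Proof.* (a) Regard a factor $z_l$ as two entries of length $l$. Sorting a word by (4) can only increase the partial sums of its lengths. So $\langle f,w\rangle$ involves only partitions whose partial sums are at least those of $w$.

The partial sums of $W(b)$ are those of its shape $\lambda$, except that they are smaller by one in the middle of a bad pair. The partial sums of a partition are concave, so at such a place the bound for $\lambda$ follows from the two neighbouring bounds. If $w>W(b)$, its partial sum at the first difference exceeds that of $\lambda$. Hence only shapes lexicographically greater than $\lambda$ occur.

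In $W(b)$ itself, apply (4) to the bad pairs from left to right. Each reversed term vanishes by the same argument. What remains is a sorted word times $z$'s, and $(*)$ applies.

(b) Let $R$ be the number of letters of parity $0$, and put
$$\omega(w)=\sum_{k_a=0}u_a+\binom{R+1}2+R\,c(0).$$
This is unchanged by the moves in (4), and for sorted words it equals $\sum_{k_a=0}\varepsilon_a$. So $w$ pairs only with the part of a class on which $\omega=\omega(w)$.

Let $n'=n-1$. On passing from $n'$ to $n$ and from $R$ to $R\pm1$, the term $R\,c(0)$ changes by $R+n'$. In BDI this uses $R\equiv N+n'$. It follows that raising a letter changes $\omega$ by $u+\gamma k+n'$.

Now apply (3) and Lemma 5.1. The derivation $\partial$ raises one letter and adds $\gamma+\zeta$ to its $v_a$, which is exactly raising as defined in §2.2. By the last paragraph, the terms belonging to $e$ are those in which a plus letter is raised.

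It remains to treat $\vartheta$. Each of its monomials has two generators $\psi,\psi'$, of different parities, and
$$\psi\psi'\otimes1+(-1)^{\gamma+\zeta}1\otimes\psi\psi'=\tfrac12\sum_{v+v'=\gamma+\zeta}\big(\psi\otimes1+(-1)^v1\otimes\psi\big)\big(\psi'\otimes1+(-1)^{v'}1\otimes\psi'\big).$$
So two letters with a common value $i'$ of $u+\gamma k$ are appended. This changes $\omega$ by $i'+1+n'$. In the terms belonging to $e$, both are therefore minus letters. One of them repeats a frozen letter, so these terms vanish by (4). ∎

### 5.3 A lower bound

View a function on a family as a vector in $(\mathbb C^2)^{\otimes M}$. By Proposition 5.2(b), $e$ acts up to sign as the standard operator that turns one $-$ into $+$.

For a word $w$, let $C_w$ be obtained by replacing each cancelled pair $(-+)$ by the invariant tensor $(-+)-(+-)$. Its greatest word is $w$, so the $C_w$ form a basis. If $w$ has $r$ surviving minus signs, then
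$$e^rC_w=r!\,C_{\tilde e^rw},\qquad e^{r+1}C_w=0.\tag{5}$$
For fixed $r$, the map $w\mapsto\tilde e^rw$ is injective.

By Proposition 5.2(a), the vector $\langle\mathrm{IC}_b,\cdot\rangle$ contains $C_{W(b)}$ with nonzero coefficient. Applying (5) with the largest $r$ that occurs gives:

**Corollary 5.3.** $e^{\ell^-(b)}\,\mathrm{IC}_b\neq0$.

## 6. The form of character sheaves

Call a perverse sheaf *anti-orbital* if it is the transform of an equivariant perverse sheaf with nilpotent support. By Lemma 4.1, its restrictions to slices are anti-orbital. Restriction to a slice also commutes with IC-extension. There are no nontrivial extensions between IC-sheaves of the same nilpotent orbit, because component groups are finite.

We use two facts in type AI from [CVX, Propositions 3.1 and 3.2, Theorem 4.1].

* Induction from the stabilizer of a Lagrangian commutes with $\mathfrak F$ and sends $\mathrm{IC}(\mathfrak{gl}_d^{rs},[\tau^t])$ to $\mathrm{IC}(\Sigma_{0,d},[\tau^t])$.
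* For $n=3$, only the regular orbit has transforms that are not of full support.

**Lemma 6.1.** *In type AI, the simple sheaves killed by $E$ are the $\mathrm{IC}(\mathcal O_{2\tau},\mathbb C)$. Their transforms are the $\mathrm{IC}(\Sigma_{0,|\tau|},[\tau^t])$.*

*Proof.* By Corollary 5.3 and Lemma 3.2, no other simple sheaf is killed by $E$. The sheaves $\mathrm{IC}(\Sigma_{0,d},[\tau^t])$ vanish near $y_0$, and there are equally many of them. So the two sets correspond under $\mathfrak F$.

By the Springer correspondence for $\mathfrak{gl}_d$, the inverse transform of $\mathrm{IC}(\Sigma_{0,d},[\tau^t])$ is induced from the orbit $\tau$. It is therefore supported on orbits $\le2\tau$. A permutation of a finite poset that never increases is the identity. ∎

**Proposition 6.2.** *Every character sheaf is $\mathrm{IC}(\Sigma_{m,d,\mu},\mathcal L)$, with $\mathcal L$ built as in §2.4 from the following data:*

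* *simple modules $\rho^0$ and $\rho^1$;*
* *an irreducible representation $\tilde\tau$ of $\mathbb Z^d\rtimes S_d$, in place of $[\tau^t]$;*
* *a character $\varphi$ of $A(\mu)$ such that $\mathrm{IC}(\mathcal O_\mu,\varphi)$ is a character sheaf.*

*The operator $(e_i^\gamma)^r$ replaces $\rho^\gamma$ by $e_i^r\rho^\gamma$.*

*Proof.* Take a point of the support with the largest number of distinct eigenvalues, and take the slice at its semisimple part. The centralizer is a product of pairs of type AI and the pair of $V_0$. The composition factors on the slice have nilpotent support modulo the centre, and the slice sheaf is constant along the centre.

By Lemma 6.1, each AI factor has size $1$, or has size $2$ with trivial action of $\mathbb Z/2$. This gives the stratum and $\varphi$.

Next, take slices where two eigenvalues of $S$ collide.

*Two simple points.* The square of the half twist $T$ is rotation for the AI pair with $n=2$. If the colours differ, $-1\in O_2$ acts nontrivially. The sheaf on the nilpotent cone is then a sum of copies of the label $(2)$ with mark $1$, so $T^2=-1$.

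If both colours are $\gamma$, all composition factors have $\omega=0$. The cone has two orbits, so $(T^2-1)^2=0$. The factors of full support are the constant sheaf and its twist by $\det$, on which $T=(-1)^\gamma$. Hence $(T-(-1)^\gamma)^2=0$.

*A simple and a double point.* The loop of one around the other is rotation for $n=3$. All composition factors come from the regular orbit. So the sheaf is semisimple with $\omega=0$, and the loop acts trivially.

*Two double points.* By Lemma 6.1, the composition factors are the two sheaves on $\Sigma_{0,2}$ with $T=\pm1$. Split the local system by the eigenvalues of $T$. Neither sheaf has self-extensions, so $T^2=1$.

By Clifford theory, $\mathcal L$ is induced from the stabilizer of a colouring. After the twist by $\prod(a-a')^{1/2}$, it extends over the divisors where points of different kinds meet. So it is an external product over three configuration spaces, with the stated relations.

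Finally, the slice defining $E$ is the region where one simple point lies outside all the others. If this point has colour $\gamma$, its loop around $0$ and all other points acts by
$$(-1)^{\dim V_0^++m_\gamma-1+m_{1-\gamma}}X_{m_\gamma}=(-1)^{n-1}X_{m_\gamma}.$$
This loop is also the quotient of the rotations for $V$ and $V'$. So the part of $E^\gamma$ that changes $\omega$ by $i+n-1$ is the IC-extension attached to $e_i\rho^\gamma$. This computation does not use simplicity of $\rho^\gamma$, so it can be iterated. ∎

## 7. Proof of Theorem A

### 7.1 The crystal operators

We use the following result [GV]. Let $\rho$ be a simple $\mathcal H_m$-module, and let $r$ be maximal with $e_i^r\rho\ne0$. Then $e_i^r\rho$ is the direct sum of $r!$ copies of the simple module $\tilde e_i^r\rho$, and the pair $(r,\tilde e_i^r\rho)$ determines $\rho$.

Let $\ell(b)$ be the largest $r$ with $e^r\mathrm{IC}_b\ne0$. By Proposition 6.2, there is a label $b^\circ$ with $e^{\ell(b)}\mathrm{IC}_b=\ell(b)!\,\mathrm{IC}_{b^\circ}$. The map $b\mapsto(\ell(b),b^\circ)$ is injective.

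**Proposition 7.1.** *$\ell(b)=\ell^-(b)$ and $b^\circ=\tilde e^{\ell(b)}b$.*

*Proof.* Put $r=\ell(b)$. Since $e\,\mathrm{IC}_{b^\circ}=0$, Corollary 5.3 gives $\ell^-(b^\circ)=0$.

On the family of $W(b^\circ)$, the vector $F=\langle\mathrm{IC}_b,\cdot\rangle$ satisfies $e^rF\ne0$ and $e^{r+1}F=0$. By (5), the words in $e^rF$ have at least $r$ more plus signs than minus signs. This excess equals $\ell^+(b^\circ)$.

So $\sigma(b)=\tilde f^rb^\circ$ is defined. The map $\sigma$ is injective, hence a permutation of the labels for $V$. By Corollary 5.3,
$$\ell^-(\sigma b)=\ell(b)\ge\ell^-(b).$$
Summing over $b$ gives equality.

Now work on the family of $W(b)$. By (5), the vector $\langle\mathrm{IC}_{b^\circ},\cdot\rangle$ contains $C_{\tilde e^rW(b)}$. So it is nonzero on some word $\ge W(\tilde e^rb)$. By Proposition 5.2(a), the label $b^\circ=\tilde e^r\sigma(b)$ either equals $\tilde e^rb$ or has lexicographically greater shape. Following a cycle of $\sigma$ excludes the second possibility. ∎

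Therefore $\tilde e_i^\gamma$ on labels corresponds under $\mathfrak F$ to $\tilde e_i$ on $\rho^\gamma$, and it leaves the other data unchanged. The terminal labels are those with $m=0$. It remains to prove Theorem A for them.

### 7.2 Terminal labels

Let $y_0$ be semisimple, with $S=1$ on a space of dimension $2a$ and with kernel $V'$. Its centralizer is the product of the AI pair of size $2a$ and the pair of $V'$.

**Lemma 7.2.** *For a terminal label $b$, the sheaf $\phi_{y_0}\mathrm{IC}_{I_ab}$ has the composition factor $\mathrm{IC}(\mathcal O_{(2a)},\mathbb C)\boxtimes\mathrm{IC}_b$.*

*Proof.* Let $x_0\in U_0$ be the sum of a regular nilpotent in the first factor and an element of the orbit of $b$. Put $\mathcal O_0=Kx_0$.

The function $\langle\cdot,y_0\rangle$ on $\mathcal O_0$ is Morse–Bott along $\mathcal O_0\cap U_0$. Indeed, its Hessian is $\pm\langle[Z,x_0],[Z',y_0]\rangle$, and $\operatorname{ad}y_0$ is invertible on the complement of its centralizer.

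Let $s$ act by a sign $s_0$ on the first factor and by signs $s_j$ on the good rows of $b$. The tangential Morse data contribute $-1$ to the power
$$\dim\mathcal O_0^s-\dim(\mathcal O_0\cap U_0)^s.$$
By the formula for orbit dimensions [CM], this exponent is congruent modulo $2$ to $\sum\min(l,2a)$, summed over the rows of $b$ in the $s_0$-eigenspace.

In AI and CI the exponent is even. In BDI the contribution is, up to a constant sign,
$$s_0^{\,\nu}\prod_{l_j<2a}s_j,\tag{6}$$
where $\nu$ is the number of good rows shorter than $2a$.

Unless the type is BDI and $\nu$ is odd, $\mathcal O_0$ is the orbit of $I_ab$. The orbit of $x_0$ in $U_0$ is then open in the support of the vanishing cycles. Their character there is $1\boxtimes b$, because (6) undoes the change of marks.

Now let the type be BDI with $\nu$ odd, and let $\mathcal O$ be the orbit of $I_ab$. Then $\mathcal O_0$ has codimension one in $\overline{\mathcal O}$, through the degeneration of $(2a+1,2a-1)$ to $(2a,2a)$. The same holds on the fixed locus of $s$, where the degeneration takes place in the $s_0$-eigenspace.

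The orbit $\mathcal O$ has no row of length $2a$, so it does not meet $U_0$ near $x_0$. Every commuting pair near $(x_0,y_0)$ can be conjugated into $U_0\times U_0$ by a small element of $K$. Hence $(x_0,y_0)$ is not a limit of conormal vectors to $\mathcal O$.

Stratified Morse theory [GM] now computes the trace of $s$ on the vanishing cycles at $x_0$. Up to a constant sign it is (6) times
$$f_s(\mathcal O_0)-h_s\,f_s(\mathcal O).$$
Here $f_s$ is the trace function of $\mathrm{IC}_{I_ab}$, and $h_s>0$ is the number of points of the complex link.

Sum over $s_0=\pm1$. The first terms cancel, because $s_0$ is trivial in the component group of $\mathcal O_0$ and $\nu$ is odd. In the second terms the two new rows have different marks, which cancels the factor $s_0$ in (6). What remains is, up to a constant sign, a positive function times the character of $b$.

So $1\boxtimes b$ has nonzero multiplicity. The orbit of $x_0$ is again open in the support, and the lemma follows. ∎

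In AI, Lemma 6.1 finishes the proof of Theorem A. In BDI and CI we use two results of [VX].

* **[VX, §3.5]** If $\mathfrak F\,\mathrm{IC}(\mathcal O,\mathcal E)$ has nilpotent support, that support is $\overline{\mathcal O}$.
* **[VX, §6.2, the case $m=0$, $k=1$]** For a character sheaf on $\Sigma_{0,1,\mu}$, the monodromy of the double point around $0$ is determined by $\mu$ and $\varphi$.

In [VX] these are stated for $S(O_p\times O_q)$. They carry over by restriction, since the loop in question is defined over that subgroup.

Let $\mathcal B$ be the set of labels whose transform has nilpotent support. For a terminal label, Proposition 6.2 gives $\xi\in\mathcal B$ with $\mathfrak F\,\mathrm{IC}_\xi=\mathrm{IC}(\mathcal O_\mu,\varphi)$.

Take slices that separate off all but one double point. By the second result, the generators of $\mathbb Z^d$ have a single eigenvalue $\sigma_\xi$ on $\tilde\tau$. So $\tilde\tau$ is some $[\tau^t]$ twisted by $\sigma_\xi$. This defines an injection from terminal labels to pairs $(\tau,\xi)$ with $\xi\in\mathcal B$.

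By Lemma 7.2, every label in $\mathcal B$ is reduced. Comparing cardinalities with Lemma 3.3, for each $V$, shows that $\mathcal B$ is the set of all reduced labels and that the injection is a bijection.

Suppose that $I_\tau\xi$ goes to $(\tau',\xi')$. Apply Lemma 7.2 once for each part of $\tau$. By Lemma 6.1, the factor $\mathrm{IC}(\mathcal O_{(2a)},\mathbb C)$ corresponds to the sign representation of $S_a$. So $\xi'=\xi$, $|\tau'|=|\tau|$, and $[\tau'^{\,t}]$ contains the sign representation of $\prod S_{\tau_j}$. By Young's rule, $\tau'\ge\tau$. Since $\tau\mapsto\tau'$ is a permutation, $\tau'=\tau$.

Rotation gives $\sigma_\xi=(-1)^{\omega(I_1\xi)+\omega(\xi)}$. This is $1$ in CI, where all marks vanish. It is also $1$ in BDI. There $I_1$ adds a bad pair or two rows of equal parity and mark, and then changes the marks of an even number of identical rows.

Finally we identify $\varphi$. Let $\varepsilon$ be the character of $\xi$, and let the involution $s$ fix $x\in\mathcal O_\mu$. On $\mathfrak p^s$, the map $f\mapsto(-1)^{\dim\mathfrak p^s}\hat f$ preserves characteristic cycles. Compare the multiplicities at the conormal vector $(x,\pm x)$ of $\mathcal O_\mu^s$. Since $\mathfrak FH=\hat H[\dim\mathfrak p]$, we get
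$$\varphi(s)=(-1)^{\dim\mathfrak p-\dim\mathfrak p^s}\varepsilon(s)=\det(s|_{\mathfrak p})\,\varepsilon(s).$$
This completes the proof of Theorem A. ∎

## 8. The remaining statements

**Proof of Corollary B.** By (1), the defining congruences say
$$\alpha_a^\gamma\equiv u_a+\gamma k_a+a+1.$$
Thus $\alpha^0_a+\alpha^1_a\equiv\lambda_a$, and equal parts of $\lambda$ have equal $\alpha_a^\gamma$. Hence $\lambda-\alpha^0-\alpha^1=2\tau$ for a partition $\tau$.

Row $a$ has sign $+$ exactly when the box following row $a$ of $\alpha^\gamma$ has residue $i$. Within a run of equal rows of $\alpha^\gamma$, all signs cancel except those of the addable and removable $i$-boxes. So $\tilde e_i^\gamma$ removes the good $i$-box of $\alpha^\gamma$, and it fixes $\alpha^{1-\gamma}$ and $\tau$. The corollary follows from Theorem A and the modular branching rule [B]. ∎

**Proof of Theorem C.** By [VX, §§4 and 6.2], each $\mathrm{IC}(\mathcal O_\mu)$ with $\mu$ as in the theorem is its own transform. The character sheaves are the $\mathrm{IC}(\check{\mathcal O}_{k,\mu},[\tau^t])$, where $S_k$ permutes the pairs of nonzero eigenvalues. The remaining braid generator acts by a scalar. That scalar is $1$, because rotation is trivial when centralizers are connected.

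Choose $y_0$ whose centralizer has a factor for $\mu$ and one factor for each part $\nu_j$. The latter is the adjoint pair $\mathfrak{gl}_{\nu_j}$ in AIII, and $(GL_{2\nu_j},Sp_{2\nu_j})$ otherwise.

In each such factor the regular orbit transforms to the sign local system. For $\mathfrak{gl}$ this is the Springer correspondence. In type AII, character sheaves come from representations of the symmetric group, and the nilpotent cone is rationally smooth [G, H]. So Proposition 4.2, with $y_0$ regular, shows that the transform has rank one. The trivial representation belongs to the zero orbit, which leaves the sign.

The Morse–Bott argument of Lemma 7.2 shows that $\phi_{y_0}\mathrm{IC}(\mathcal O_\lambda)$ contains the external product of $\mathrm{IC}(\mathcal O_\mu)$ with the IC-sheaves of these regular orbits. By Lemma 4.1 and Young's rule,
$$\mathfrak F\,\mathrm{IC}(\mathcal O_\lambda)=\mathrm{IC}(\check{\mathcal O}_{|\nu|,\mu},[\tau^t])\quad\text{with }\tau\ge\nu.$$
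Since $\mathfrak F$ is a bijection, $\tau=\nu$. ∎
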